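\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\title{\textbf{Approximation of maps into real algebraic surfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cinf}{\mathcal{C}^{\infty}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}
\maketitle

\paragraph{Abstract.} We determine, up to one birational type, the real algebraic surfaces $Y$ for which homotopy is the only obstruction to approximating smooth maps from connected varieties by regular maps. If $X$ is compact, connected, nonsingular and of dimension at least two, then the closure of the set of regular maps in $\Cinf(X,Y)$ is a union of homotopy classes when $Y$ is geometrically rational, and is nowhere dense otherwise. This covers conic bundles with any number of real components. The type left undecided is that of del Pezzo surfaces of degree one with five real components. For surfaces with at most three real components, we show that unirationality, quasi-malleability and malleability are equivalent. In every dimension, we prove that if regular maps from a single variety of larger dimension are somewhere dense, then the target is rationally connected.

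\section{Introduction and main results}

Which smooth maps between real algebraic varieties are limits of regular maps? Such a limit is always homotopic to a regular map, and one would like to know the targets for which the converse holds. We study this question when the target is a surface.

Real algebraic varieties and regular maps are understood as in \cite{BCR}. Topological terms refer to the Euclidean topology unless the Zariski topology is named. The space $\Cinf(X,Y)$ of smooth maps carries the weak $\Cinf$ topology, and $\mathcal{R}(X,Y)$ is its subset of regular maps.

Following Banecki and Kucharz \cite{BaK}, we say that a nonsingular variety $Y$ has the \emph{approximation property} (AP) if, for every nonsingular $X$, each smooth map $X\to Y$ homotopic to a regular map lies in the closure of $\mathcal{R}(X,Y)$. We call $Y$ \emph{malleable} if it has a \emph{dominating spray}, that is, a regular map $s:Y\times\R^N\to Y$ such that, for every $y\in Y$, we have $s(y,0)=y$ and $s(y,\cdot)$ is a submersion at $0$. (Nontrivial vector bundles give the same notion \cite[Lemma 2.2]{BoK2}.) It is proved in \cite{BaK} that the AP is equivalent to a weaker spray condition, called quasi-malleability, and that the AP with interpolation is equivalent to malleability. For irreducible $Y$ one has
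\begin{equation}\label{eq:chain}
\text{malleable}\ \Longrightarrow\ \text{AP}\ \Longrightarrow\ \text{unirational},
\end{equation}
and both converses are left open there.

Homogeneous spaces \cite{BoK2}, nonsingular retract rational varieties \cite{BaK,Ba2} and smooth cubic hypersurfaces of dimension at least two \cite[Proposition 6.2]{Ba1} are malleable. The compact irreducible surfaces in this list have at most two connected components, whereas a unirational surface can have any number of them. More is known when the source is a curve \cite{BoK1,BW,Wu}. In particular, Benoist and Wittenberg \cite{BW} treat maps from curves into conic bundles. The sources in this paper have arbitrary dimension.

A \emph{model} of an irreducible nonsingular variety $Y$ is a smooth projective geometrically irreducible $\R$-scheme $\mathbf{Y}$ such that $Y$ is isomorphic to a Zariski open subset of $\mathbf{Y}(\R)$. Models exist by resolution of singularities, and $Y=\mathbf{Y}(\R)$ if $Y$ is compact. The number $c(Y)$ of connected components of $\mathbf{Y}(\R)$ does not depend on the model. We call $Y$ \emph{geometrically rational}, or \emph{rationally connected}, if the complex variety $\mathbf{Y}_\C$ is rational, or rationally connected.

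\begin{definition}
Let $Y$ be an irreducible nonsingular real algebraic variety.
\begin{enumerate}
\item[(1)] (Connected AP). The variety $Y$ has the \emph{connected AP} if the condition defining the AP holds for all connected nonsingular varieties $X$.
\item[(2)] (Exceptional surface). The variety $Y$ is an \emph{exceptional surface} if its models are birational over $\R$ to a del Pezzo surface of degree one whose real locus has five connected components.
\end{enumerate}
\end{definition}

Our main result is the following.

\begin{theorem}[Surfaces with the connected AP]\label{thm:main}
Let $Y$ be a compact irreducible nonsingular real algebraic surface that is not exceptional. The following conditions are equivalent:
\begin{enumerate}
\item[(a)] The surface $Y$ is geometrically rational.
\item[(b)] For every nonsingular variety $X$, each smooth map $X\to Y$ that is homotopic to a regular map and takes values in one connected component of $Y$ lies in the closure of $\mathcal{R}(X,Y)$.
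\item[(c)] The surface $Y$ has the connected AP.
\item[(d)] The surface $Y$ is unirational.
\end{enumerate}
If they hold, then \textnormal{(b)} also holds for continuous maps from possibly singular varieties, in the compact-open topology.
\end{theorem}

\begin{example}[Conic bundles]\label{ex:conic}
Let $f$ be a real polynomial of degree $2r\geq2$ with negative leading coefficient and $2r$ distinct real roots. Identify $\C$ with $\R^2$ and set
$$Y_f:=\{(z,w)\in\R\times\C:\ |w|^2=f(z)\}.$$
This geometrically rational surface consists of $r$ spheres. Theorem \ref{thm:main} applies to it and to all its iterated blow-ups. For $r\geq4$ we know of no dominating spray or quasi-spray on $Y_f$, and the proof does not use one.
\end{example}

For surfaces with few components, both implications in \eqref{eq:chain} can be reversed.

\begin{theorem}[Malleable surfaces]\label{thm:few}
Let $Y$ be an irreducible nonsingular real algebraic surface. Assume that $c(Y)\leq3$, or that $Y$ has a model obtained from a del Pezzo surface of degree two by a sequence of blow-ups. Then
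$$Y\text{ is malleable}\iff Y\text{ has the AP}\iff Y\text{ is unirational}.$$
\end{theorem}

In the opposite direction, Ghiloni \cite{Gh} showed that regular maps into a variety that is generic in his sense are nowhere dense. The next theorem gives this conclusion for every target that is not rationally connected, provided the source has large enough dimension.

\begin{theorem}[Nowhere density]\label{thm:rigid}
Let $X$, $Y$ be irreducible nonsingular real algebraic varieties with $\dim X>\dim Y$ or $\dim X=\dim Y=2$. If $Y$ is not rationally connected, then $\mathcal{R}(X,Y)$ is nowhere dense in $\Cinf(X,Y)$.
\end{theorem}

Unlike the second implication in \eqref{eq:chain}, which is obtained by taking $X=\R^n$, this concerns one arbitrary source, possibly of general type. For surfaces we deduce a dichotomy.

\begin{theorem}[Dichotomy]\label{thm:dich}
Let $Y$ be an irreducible nonsingular real algebraic surface, and let $X$ be a compact connected nonsingular variety with $\dim X\geq2$.
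\begin{enumerate}
\item[(1)] The set $\mathcal{R}(X,Y)$ is nowhere dense in $\Cinf(X,Y)$ if and only if $Y$ is not geometrically rational.
\item[(2)] If $Y$ is geometrically rational and not exceptional, then the closure of $\mathcal{R}(X,Y)$ consists exactly of the smooth maps homotopic to regular maps. In particular, it is open and closed.
\end{enumerate}
\end{theorem}

These results do not settle the converses of \eqref{eq:chain} in general. For the AP of compact surfaces, two cases remain open: exceptional surfaces, and maps meeting several components of a conic bundle that has at least four components. We also do not decide whether these surfaces are malleable.

Section \ref{sec:germs} constructs sprays on blow-ups and on quartic double planes. In Section \ref{sec:conic} we show that each component of a minimal conic bundle has a copy inside a malleable surface, with regular maps going in both directions. Section \ref{sec:proofs} carries this structure through blow-ups and proves Theorems \ref{thm:main} and \ref{thm:few}. Theorems \ref{thm:rigid} and \ref{thm:dich} are proved in Section \ref{sec:rigid}.

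\section{Germs of sprays}\label{sec:germs}

We use the following results from \cite[Theorems 1.3, 1.9, 1.12, Example 1.8 and Proposition 6.2]{BaK}.

\begin{theorem}[Banecki--Kucharz]\label{thm:BK}
Let $W$ be a nonsingular real algebraic variety.
\begin{enumerate}
\item[(1)] Suppose $W$ is malleable. Let $U$ be an open subset of a nonsingular variety $X$, and let $f:U\to W$ be a smooth map homotopic to the restriction of a regular map $X\to W$. Then $f$ is a $\Cinf$ limit of restrictions of regular maps $X\to W$. The same holds for continuous $f$ and possibly singular $X$, in the compact-open topology.
\item[(2)] Zariski open subsets of a malleable variety are malleable.
\item[(3)] Suppose $W$ is covered by Zariski open sets $U$, each carrying a regular map $s:U\times\R^n\to W$ such that, for all $y\in U$, we have $s(y,0)=y$ and $s(y,\cdot)$ is a submersion at $0$. Then $W$ is malleable.
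\end{enumerate}
\end{theorem}

By a \emph{dominating germ} at $y_0\in Y$ we mean a regular map $s$ from a Zariski open neighborhood of $(y_0,0)$ in $Y\times\R^n$ to $Y$ such that $s(y,0)=y$ wherever this is defined, and $s(y_0,\cdot)$ is a submersion at $0$.

\begin{lemma}\label{lem:germ}
A nonsingular variety with a dominating germ at each point is malleable.
\end{lemma}
\begin{proof}
Let $s$ be a dominating germ at $y_0$, with domain $\Omega$. The points $y$ such that $(y,0)\in\Omega$ and $s(y,\cdot)$ is a submersion at $0$ form a Zariski open neighborhood $U$ of $y_0$. By \cite[Lemma 2.10]{Ku}, there is a positive regular function $\varepsilon$ on $U$ such that $(y,\varepsilon(y)v/(1+\|v\|^2))\in\Omega$ for all $(y,v)\in U\times\R^n$. Evaluating $s$ at this point gives a map as in Theorem \ref{thm:BK}(3).
\end{proof}

The next proof presents an \'etale neighborhood as a hypersurface. A related device is used for blow-ups of uniformly rational varieties in \cite{Gr,BB}.

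\begin{lemma}\label{lem:blowup}
Let $Y$ be a malleable variety, and let $b:\tilde Y\to Y$ be its blow-up at a point $p$. Then $\tilde Y$ is malleable.
\end{lemma}
\begin{proof}
The complement of $b^{-1}(p)$ is malleable by Theorem \ref{thm:BK}(2). It therefore suffices to find a dominating germ at each point $e\in b^{-1}(p)$. We regard $e$ as a line in $T_pY$.

Let $n=\dim Y$, and let $x=(x_1,\ldots,x_n)$ generate the maximal ideal $\mathfrak m$ of the local ring $\OO_{Y,p}$ of regular germs. Restrict a dominating spray to a suitable $n$-dimensional space of parameters. This gives a regular map $s:Y\times\R^n\to Y$ with $s(y,0)=y$, such that the germ $\Psi(y,v):=x(s(y,v))$ has invertible derivative $\partial_v\Psi(p,0)$.

The ring $\OO_{Y\times\R^n,(p,0)}/(\Psi)$ is then a localization of an \'etale $\OO_{Y,p}$-algebra, and its residue field is $\R$. By the local structure of \'etale algebras \cite[Tag 00UE]{St}, it is isomorphic over $\OO_{Y,p}$ to $\OO_{Y\times\R,(p,0)}/(h)$, where $h=h(y,T)$ satisfies
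$$h(p,0)=0,\qquad\partial_Th(p,0)\neq0.$$
Lift the images of the coordinates $v_i$ to germs $\psi_i(y,T)$, and put $\psi=(\psi_1,\ldots,\psi_n)$. Then $\psi(p,0)=0$, and all components of $\Psi(y,\psi(y,T))$ are divisible by $h$.

After replacing $T$ by $T+\gamma(y)$ for a suitable $\gamma\in\mathfrak m$, we may assume that the differential of $h(\cdot,0)$ at $p$ does not vanish on $e$. Then $h(b(\cdot),0)$ generates the ideal $\mathfrak m\OO_{\tilde Y,e}$. Writing $y=b(\tilde y)$, we see that
$$w_0(\tilde y):=-\psi(y,0)/h(y,0)$$
is regular at $e$. For $(T,w)\in\R\times\R^n$ set
$$s_1(\tilde y,T,w):=s\bigl(y,\ \psi(y,T)+h(y,T)(w_0(\tilde y)+w)\bigr).$$
We have $s_1(\tilde y,0,0)=y$ and
\begin{equation}\label{eq:factor}
x\circ s_1=h(y,T)\,\Gamma(\tilde y,T,w)
\end{equation}
for an $\R^n$-valued germ $\Gamma$ that is regular at $(e,0,0)$. Setting $(T,w)=(0,0)$ shows that $\Gamma(e,0,0)\neq0$. Near $b^{-1}(p)$, the variety $\tilde Y$ consists of the pairs $(y,\ell)\in Y\times\PP^{n-1}(\R)$ with $x(y)\in\ell$. Hence $\tilde s:=(s_1,[\Gamma])$ is a regular germ with values in $\tilde Y$, and $\tilde s(\tilde y,0,0)=\tilde y$.

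Differentiating \eqref{eq:factor} in $w$ and cancelling $h$ gives $\partial_w\Gamma(e,0,0)=\partial_v\Psi(p,0)$. Since $s_1(e,0,w)=p$, the $w$-derivatives of $\tilde s$ at $(e,0,0)$ span the tangent space of $b^{-1}(p)$. At the same point, $\partial_T(x\circ s_1)=\partial_Th\cdot\Gamma\neq0$, so $\partial_T\tilde s$ is transverse to $b^{-1}(p)$. Thus $\tilde s$ is a dominating germ.
\end{proof}

The following proposition adapts the moving involutions of Kaliman--Zaidenberg \cite{KZ} and Dvorsky--Kaliman--Zaidenberg \cite{DKZ}, who treat smooth varieties over algebraically closed fields. We need a real version in which the branch curve may be singular.

\begin{proposition}\label{prop:double}
Let $F$ be a square-free real ternary quartic form, and let $\mathbf D\subset\PP(1,1,1,2)$ be the surface $y^2=F$. If $\mathbf D$ is unirational over $\R$, then the variety $D$ of its nonsingular real points is malleable.
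\end{proposition}
\begin{proof}
Let $\kappa:\mathbf D\to\PP^2$ be the double cover, with branch curve $B=\{F=0\}$. Call a line $\ell$ \emph{transverse} if it meets $B$ in four distinct complex points. In that case $E_\ell:=\kappa^{-1}(\ell)$ is a smooth curve of genus one contained in the smooth locus of $\mathbf D$.

Let $\Omega\subset\mathbf D\times\mathbf D$ be the open subscheme of pairs $(p,x)$ such that $\kappa(p)$ and $\kappa(x)$ are distinct and span a transverse line $\ell$. The curves $E_\ell$ with origin $p$ form an elliptic scheme over $\Omega$. Taking the inverse of $x$ defines an $\R$-morphism $\iota:\Omega\to\mathbf D$, characterized by the linear equivalence $x+\iota(p,x)\sim2p$ on $E_\ell$. On the open subset $\Omega'\subset\Omega$ where $\kappa(\iota(p,x))\neq\kappa(p)$, we have
\begin{equation}\label{eq:inv}
(p,\iota(p,x))\in\Omega,\qquad\iota(p,\iota(p,x))=x.
\end{equation}

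Fix $x_0\in D$. The curve $B$ is reduced and $\kappa(x_0)$ is not one of its singular points, so a general line $\ell$ through $\kappa(x_0)$ is transverse. On $E_\ell$ with origin $x_0$, the map $p\mapsto\iota(p,x_0)$ is multiplication by $2$. The covering involution has the form $p\mapsto a-p$, so $\kappa(2p)=\kappa(p)$ holds for only finitely many $p\in E_\ell$. Consequently, $P:=\{p:(p,x_0)\in\Omega'\}$ is a nonempty open subscheme of $\mathbf D$, and $e:=\iota(\cdot,x_0):P\to\mathbf D$ is dominant.

Choose a dominant rational map $\varphi:\mathbb A^2\dashrightarrow P$ over $\R$. After a real translation, we may assume that $\varphi$ is defined at $0$ and that $e\circ\varphi$ is \'etale there. By \eqref{eq:inv}, the map
$$s(x,t):=\iota\bigl(\varphi(t),\iota(\varphi(0),x)\bigr)$$
is regular near $(x_0,0)$ and satisfies $s(x,0)=x$. Differentiating the identity $\iota(\varphi(t),e(\varphi(t)))=x_0$ gives
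$$\partial_ts(x_0,0)=-J\circ d_0(e\circ\varphi),$$
where $J$ is the differential of $\iota(\varphi(0),\cdot)$ at $e(\varphi(0))$. The map $J$ is invertible by \eqref{eq:inv}. So $s$ is a dominating germ at $x_0$, and Lemma \ref{lem:germ} applies.
\end{proof}

\section{Regular maps between conic bundles}\label{sec:conic}

We recall three facts about real surfaces. A \emph{minimal conic bundle} is a smooth projective real surface with a conic bundle structure over $\PP^1$ in which every singular fiber lies over a real point and consists of two conjugate lines.

\begin{enumerate}
\item[(F1)] Every smooth projective geometrically rational real surface with a real point is obtained, by successively blowing up real points and pairs of conjugate points, from one of the following: a surface rational over $\R$; a minimal conic bundle with $2r\geq4$ singular fibers and $r$ real components; a del Pezzo surface of degree two with four real components; a del Pezzo surface of degree one with five real components. This is Comessatti's classification; see \cite[Chapter 4]{Ma} or \cite{BM}.
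\item[(F2)] If two minimal conic bundles have singular fibers and their real loci have the same image in $\PP^1(\R)$, then these real loci are isomorphic real algebraic varieties (Blanc--Mangolte \cite{BM}).
\item[(F3)] Every smooth geometrically rational real surface with a real point is unirational over $\R$. This is classical except in the exceptional case, which is due to Cheltsov, Loginov, Orlov and Prokhorov \cite{CLOP}.
\end{enumerate}

The surface $Y_f$ of Example \ref{ex:conic} is the real locus of a minimal conic bundle. Its components lie over the $r$ intervals on which $f\geq0$. We call these intervals the \emph{bands} of $f$, and the complementary arcs of $\PP^1(\R)$ its \emph{gaps}. By (F2) and a change of coordinate on $\PP^1$, the real locus of each conic bundle in (F1) is isomorphic to some $Y_f$.

\begin{lemma}\label{lem:small}
If $\deg f$ is $4$ or $6$, then $Y_f$ is malleable.
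\end{lemma}
\begin{proof}
In view of (F3), Proposition \ref{prop:double} and Theorem \ref{thm:BK}(2), it is enough to realize $Y_f$ as a Zariski open subset of the nonsingular real locus of a double plane with square-free branch quartic.

If $\deg f=4$, write $w=x+iy$. The equation of $Y_f$ becomes $y^2=f(z)-x^2$, and the right-hand side is an irreducible polynomial of degree four.

If $\deg f=6$, let $q_1,q_2,q_3$ be the monic quadratic polynomials vanishing at the endpoints of the three bands. Consider the surface $\mathbf Z\subset\PP^1\times\PP^2$ obtained by homogenizing
$$q_1(z)x_1^2+q_2(z)x_2^2+q_3(z)x_3^2=0.$$
It is smooth because $q_1q_2q_3$ has simple roots. At a root of one $q_i$ the other two are positive, so $\mathbf Z$ is a minimal conic bundle. Its real locus projects onto the union of the bands, and (F2) gives $\mathbf Z(\R)\cong Y_f$.

Write the equation as $Az^2+Bz+C=0$, where $A=x_1^2+x_2^2+x_3^2$. The bands have distinct midpoints, so $A$ and $B$ are independent linear forms in the $x_i^2$. Hence $\Sigma:=\{A=B=C=0\}\subset\PP^2$ is finite, and it has no real points. Over $\PP^2\setminus\Sigma$, the surface $\mathbf Z$ is isomorphic to the double plane $y^2=B^2-4AC$. This double plane therefore has finitely many singular points, none of them real. So $B^2-4AC$ is square-free, and the real locus of the double plane is isomorphic to $Y_f$.
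\end{proof}

\begin{lemma}\label{lem:lift}
Let $f,g$ be polynomials as in Example \ref{ex:conic}. Let $R:\R\to\R$ be a regular function such that $(f\circ R)/g$ is regular and positive on $\R$. Then there is $k\in\C(z)$, without real zeros or poles, such that
$$(z,w)\mapsto(R(z),k(z)w)$$
is a regular map $Y_g\to Y_f$. This map is a local diffeomorphism wherever $R'(z)\neq0$. If $R$ maps a band of $g$ diffeomorphically onto a band of $f$, then it restricts to a diffeomorphism of the corresponding spheres.
\end{lemma}
\begin{proof}
The zeros and poles of $(f\circ R)/g$ in $\C$ come in nonreal conjugate pairs, so this function equals $|k|^2$ on $\R$ for some $k$ as stated. Multiplication of $w$ by $k(z)$ identifies $Y_g$ with $\{|w|^2=f(R(z))\}$, which is the base change of $Y_f$ by $R$. All assertions follow.
\end{proof}

The next proposition is the main step. The map $\pi$ in it comes from a base change with small real image, in the spirit of the classical unirationality argument for real conic bundles \cite{Is}. Here the image is chosen slightly larger than a band, so that $\pi$ is a covering of the whole sphere. What makes $\pi$ useful for approximation is the regular map $\rho$ in the reverse direction.

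\begin{proposition}\label{prop:copy}
Let $\deg f\geq4$, and let $S$ be a connected component of $Y_f$. There exist a polynomial $q$ of degree four as in Example \ref{ex:conic}, a component $S'$ of $Y_q$, and regular maps
$$\pi:Y_q\to Y_f,\qquad\rho:Y_f\to Y_q$$
with the following properties:
\begin{enumerate}
\item[(1)] $\pi$ is a local diffeomorphism with image $S$, and it maps $S'$ diffeomorphically onto $S$;
\item[(2)] $\rho|_S$ is homotopic to $(\pi|_{S'})^{-1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
After an affine change of $z$, the sphere $S$ lies over $[-a,a]$ with $0<a<1$, and $f$ has no roots in $[-1,1]$ other than $\pm a$. Thus $f(z)=(a^2-z^2)g(z)$ with $g>0$ on $[-1,1]$. Put
$$P(u):=\frac{u^2-1}{u^2+1},\qquad q(u):=a^2(u^2+1)^2-(u^2-1)^2.$$
The polynomial $q$ has negative leading coefficient. Its bands are $[-\beta,-\alpha]$ and $[\alpha,\beta]$, where $\alpha=\sqrt{(1-a)/(1+a)}$ and $\beta=1/\alpha$. Since $P(\R)\subset[-1,1]$, we have
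$$\frac{f(P(u))}{q(u)}=\frac{g(P(u))}{(u^2+1)^2}>0\quad\text{for all }u\in\R.$$
The function $P$ maps each band of $q$ diffeomorphically onto $[-a,a]$. Lemma \ref{lem:lift} therefore gives a map $\pi$ satisfying (1), where $S'$ is the sphere over $[\alpha,\beta]$.

To construct $\rho$, we look for a function $R:\PP^1(\R)\to(0,\infty)$ such that:
\begin{enumerate}
\item[(i)] $R$ maps $[-a,a]$ onto $[\alpha,\beta]$ with positive derivative;
\item[(ii)] $R$ takes a value in $\{\alpha,\beta\}$ exactly at the roots of $f$, and $R'\neq0$ there;
\item[(iii)] $\alpha<R<\beta$ exactly in the interiors of the bands of $f$.
\end{enumerate}
A smooth function of this kind is obtained by going once around the circle $\PP^1(\R)$. On $[-a,a]$ it increases from $\alpha$ to $\beta$. On the next gap it stays above $\beta$. On the next band, which differs from $[-a,a]$ because $\deg f\geq4$, it decreases from $\beta$ to $\alpha$. On every remaining gap it stays in $(0,\alpha)$. On every remaining band it rises from $\alpha$ and returns to $\alpha$ without reaching $\beta$.

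Approximate this function in the $\mathcal C^1$ topology by a regular function on $\PP^1(\R)$, and add a small regular correction to restore its values at the roots of $f$. By compactness and the nonvanishing of the derivative in (ii), the resulting regular function $R$ is positive and still satisfies (i)--(iii).

Now $q\circ R$ and $f$ have the same real zeros, all simple, and the same sign elsewhere on $\R$. Lemma \ref{lem:lift} gives a regular map $\rho:Y_f\to Y_q$ that takes $S$ diffeomorphically onto $S'$. The diffeomorphism $\pi\circ\rho|_S$ of $S$ has the form
$$(z,w)\mapsto\bigl(P(R(z)),\lambda(z)w\bigr),\qquad\lambda(z)\in\C\setminus\{0\}.$$
It fixes the point $(a,0)$. Near this point $w$ is a coordinate on $S$, and the derivative there is multiplication by $\lambda(a)$. So $\pi\circ\rho|_S$ has degree one and is homotopic to the identity of the sphere. This proves (2).
\end{proof}

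\section{Real algebraic surfaces with the connected AP}\label{sec:proofs}

We isolate the structure provided by Proposition \ref{prop:copy}.

\begin{definition}
Let $S$ be a connected component of a compact nonsingular surface $Y$. A \emph{malleable copy} of $S$ consists of:
\begin{enumerate}
\item[(1)] a compact malleable surface $W$ and a regular local diffeomorphism $\pi:W\to Y$ with image $S$;
\item[(2)] a component $S'$ of $W$ that $\pi$ maps diffeomorphically onto $S$, with inverse $\sigma:S\to S'$;
\item[(3)] a regular map $\rho:Y^\circ\to W$, defined on a Zariski open set $Y^\circ\supset S$, such that $\rho|_S$ is homotopic to $\sigma$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:transfer}
Suppose that $S$ has a malleable copy. Then every smooth map $f:X\to Y$ from a nonsingular variety that takes values in $S$ and is homotopic to a regular map lies in the closure of $\mathcal R(X,Y)$. The same holds for continuous $f$ and possibly singular $X$, in the compact-open topology.
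\end{lemma}
\begin{proof}
Let $f_0$ be a regular map homotopic to $f$. The homotopy stays in $S$, so $\rho\circ f_0:X\to W$ is defined and regular, and it is homotopic to $\sigma\circ f$. By Theorem \ref{thm:BK}(1), the map $\sigma\circ f$ is a limit of regular maps $g_j:X\to W$. The regular maps $\pi\circ g_j$ converge to $f$.
\end{proof}

\begin{lemma}\label{lem:copyblow}
Let $b:\tilde Y\to Y$ be the blow-up at a point $p$. If $S$ has a malleable copy, then so does the component $\tilde S:=b^{-1}(S)$ of $\tilde Y$.
\end{lemma}
\begin{proof}
If $p\notin S$, we keep $W$ and $\pi$ and remove $p$ from $Y^\circ$. Assume that $p\in S$.

Let $\tilde W$ be the blow-up of $W$ at the finite set $\pi^{-1}(p)$. It is malleable by Lemma \ref{lem:blowup}. Since $\pi$ has invertible differential, it lifts to a regular local diffeomorphism $\tilde\pi:\tilde W\to\tilde Y$ with image $\tilde S$. The component over $S'$ is mapped diffeomorphically onto $\tilde S$. Let $\tilde\sigma$ be the inverse diffeomorphism.

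We now adjust $\rho$ so that it lifts too. Theorem \ref{thm:BK}(1), applied to the open subset $S$ of $Y^\circ$, gives a regular map $\rho_1:Y^\circ\to W$ with $\rho_1|_S$ as close to $\sigma$ as we wish. Let $s:W\times\R^N\to W$ be a dominating spray. By the implicit function theorem, there is a small vector $v$ with $s(\rho_1(p),v)=\sigma(p)$. The regular map $\rho_2:=s(\rho_1(\cdot),v)$ is still $\mathcal C^1$ close to $\sigma$ on $S$. Hence $\rho_2(S)\subset S'$, and
$$\theta:=\pi\circ\rho_2|_S$$
is a diffeomorphism of $S$ that fixes $p$ and is $\mathcal C^1$ close to the identity.

The differential of $\pi\circ\rho_2$ at $p$ is invertible, so $p$ is isolated in $(\pi\circ\rho_2)^{-1}(p)$ for the Zariski topology. The rest of this fiber is therefore Zariski closed in $Y^\circ$. It does not meet $S$, and we remove it from $Y^\circ$. Then $\rho_2$ lifts to a regular map $\tilde\rho:b^{-1}(Y^\circ)\to\tilde W$. On $\tilde S$ we have $\tilde\rho=\tilde\sigma\circ\tilde\theta$, where $\tilde\theta$ is the diffeomorphism induced by $\theta$.

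Moving along short geodesics joins $\theta$ to the identity through a smooth path of diffeomorphisms that fix $p$. The induced maps of $\tilde S$ form a homotopy from $\tilde\theta$ to the identity. Hence $\tilde\rho|_{\tilde S}$ is homotopic to $\tilde\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:few}]
By \eqref{eq:chain}, it remains to show that $Y$ is malleable if it is unirational. In that case $Y$ is geometrically rational by Castelnuovo's theorem. By the hypothesis and (F1), some model $\mathbf Y$ is obtained by blow-ups from a surface $\mathbf Y_0$ that is rational over $\R$, or a minimal conic bundle with two or three real components, or a del Pezzo surface of degree two.

In each case $\mathbf Y_0(\R)$ is malleable. For rational surfaces this is \cite[Corollary 1.10 and Example 1.11]{BaK}, and for conic bundles it is Lemma \ref{lem:small}. A del Pezzo surface of degree two is a double plane branched along a smooth quartic, so (F3) and Proposition \ref{prop:double} apply to it.

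Blowing up a pair of nonreal conjugate points does not change the real locus as a real algebraic variety. Blowing up a real point preserves malleability by Lemma \ref{lem:blowup}. Thus $\mathbf Y(\R)$ is malleable, and so is its Zariski open subset $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (a), and apply (F1) to a model of $Y$. The last case of (F1) is excluded. In the first and third cases, $Y$ is malleable by (F3) and Theorem \ref{thm:few}. Then (b) and its continuous version follow from Theorem \ref{thm:BK}(1).

In the second case, $Y$ is isomorphic to an iterated blow-up at points of some $Y_f$ with $\deg f\geq4$. Every component of $Y_f$ has a malleable copy, by Proposition \ref{prop:copy} and Lemma \ref{lem:small}. By Lemma \ref{lem:copyblow} and induction, so does every component of $Y$. Lemma \ref{lem:transfer} now gives (b) and its continuous version.

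It is clear that (b) implies (c). If (c) holds, choose a smooth open embedding $\R^2\to Y$. It is homotopic to a constant map, so it is a limit of regular maps. A close enough regular map has rank two at $0$, and its image is Zariski dense. This gives (d). Finally, (d) implies (a) by Castelnuovo's theorem.
\end{proof}

\section{Targets that are not rationally connected}\label{sec:rigid}

We need two standard results. First, a smooth projective complex variety that is not rationally connected admits a dominant rational map to a smooth projective variety of positive dimension that is not uniruled \cite{GHS}. Second, a smooth projective complex variety $Z$ is uniruled if a curve of negative $K_Z$-degree passes through its general point \cite{MM}.

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Choose models $\mathbf X\subset\PP^M$ and $\mathbf Y$, and let $H$ be the hyperplane class of $\mathbf X$. Let $\mu:\mathbf Y_\C\dashrightarrow Z$ be a dominant map, where $Z$ is smooth, projective, not uniruled and of dimension $d\geq1$. Put $m=\dim X$. There are two cases.
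\begin{enumerate}
\item[(A)] $m>d$. We put $k=1$ and choose a nonzero rational section $\omega$ of $K_Z$.
\item[(B)] $m=d=2$. The surface $Z$ has nonnegative Kodaira dimension, and we choose a nonzero regular section $\omega$ of $K_Z^{\otimes k}$ for some $k\geq1$.
\end{enumerate}
On a dense Zariski open subset $Y_1$ of $Y$, the tensor $\eta:=\mu^*\omega$ is locally the $k$-th power of a nowhere vanishing complex-valued $d$-form. The maps $f\in\Cinf(X,Y)$ for which $f^*\eta$ is nonzero at some point of $f^{-1}(Y_1)$ form an open set. This set is dense, because $m\geq d$ and the $1$-jet of a map at a point can be perturbed freely.

Suppose that the closure of $\mathcal R(X,Y)$ contains a nonempty open set $\mathcal U$. Then there are a regular map $f_0\in\mathcal U$ and a point $x_0\in f_0^{-1}(Y_1)$ at which $f_0^*\eta\neq0$. Choose real affine coordinates in $\PP^M$ centered at $x_0$, such that the first $m$ of them, $x_1,\ldots,x_m$, are local coordinates on $X$. The coordinate fields $\partial_1,\ldots,\partial_m$ are rational vector fields on $\mathbf X$. Put
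$$A:=\partial_1\wedge\cdots\wedge\partial_d,\qquad\text{and in case (A)}\quad B:=\partial_{d+1}\wedge\partial_2\wedge\cdots\wedge\partial_d.$$
After renumbering $x_1,\ldots,x_m$, the function $f_0^*\eta(A^{\otimes k})$ has no zero on a small compact segment $I\subset f_0^{-1}(Y_1)$ of the curve $x_2=\cdots=x_m=0$. Shrink $\mathcal U$ around $f_0$ so that every $f\in\mathcal U$ maps $I$ into $Y_1$ and has the same nonvanishing property. For $f\in\mathcal U$, define $r_f:I\to\C$ by
$$r_f:=\frac{f^*\eta(B)}{f^*\eta(A)}-\frac{f_0^*\eta(B)}{f_0^*\eta(A)}\quad\text{in case (A)},\qquad
r_f:=\frac{f^*\eta(A^{\otimes k})}{f_0^*\eta(A^{\otimes k})}-1\quad\text{in case (B)}.$$

\medskip\noindent\emph{Claim.} There is an integer $N$ such that, for every regular $g\in\mathcal U$, the function $\operatorname{Re}r_g$ either vanishes identically on $I$ or has at most $N$ zeros there.

\medskip
Fix an effective divisor $\Delta$ on $\mathbf X_\C$ that bounds the poles of $A$ and, in case (A), those of $B$. Degrees of divisors are taken with respect to $H^{m-1}$. For regular $g\in\mathcal U$, the rational map $G:=\mu\circ g:\mathbf X_\C\dashrightarrow Z$ is dominant, and it is defined outside a closed set of codimension at least two.

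In case (A), let $L$ be the line bundle on $\mathbf X_\C$ that extends $G^*K_Z$. General complete intersection curves of class $H^{m-1}$ avoid the indeterminacy locus of $G$ and pass through general points. If $L\cdot H^{m-1}$ were negative, their images would make $Z$ uniruled. So $L\cdot H^{m-1}\geq0$. The differential of $G$ extends to a morphism $L\to\Omega^d_{\mathbf X_\C}$. Contracting it with $A$ and $B$ gives sections $s_A\neq0$ and $s_B$ of $\OO(\Delta)\otimes L^{-1}$, and
$$g^*\eta(B)/g^*\eta(A)=s_B/s_A.$$
The polar divisor of this function has degree at most $(\Delta-L)\cdot H^{m-1}\leq\Delta\cdot H^{m-1}$.

In case (B), $G^*\omega$ is a regular pluricanonical form on $\mathbf X_\C$, so the poles of $g^*\eta(A^{\otimes k})$ are bounded by $k\Delta$.

In both cases, $r_g$ is the restriction of a rational function that is regular along $I$ and whose polar divisor has degree bounded independently of $g$. Averaging with the conjugate function gives the same statement for $\operatorname{Re}r_g$, with some bound $N$. Suppose that $\operatorname{Re}r_g$ is not identically zero on $I$. Then its zeros on $I$ are isolated points of the intersection of a divisor of degree at most $N$ with the linear space $x_2=\cdots=x_m=0$. B\'ezout's theorem proves the claim.

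\medskip
Choose distinct points $p_1,\ldots,p_{N+2}$, in this order along $I$. Let $\xi$ be a compactly supported smooth vector field on $X$ that vanishes at every $p_j$ and has the following linear part there. In case (A) it sends $\partial_{d+1}$ to $(-1)^j\partial_1$, in case (B) it sends $\partial_1$ to $(-1)^j\partial_1$, and in both cases it annihilates the other coordinate vectors. Let $\Phi_t$ be the flow of $\xi$. For small $t>0$, the map $f:=f_0\circ\Phi_t$ belongs to $\mathcal U$, and
$$r_f(p_j)=(-1)^jt\quad\text{in case (A)},\qquad r_f(p_j)=e^{(-1)^jkt}-1\quad\text{in case (B)}.$$
These real numbers alternate in sign. If $g\in\mathcal U$ is a regular map close enough to $f$, then the numbers $\operatorname{Re}r_g(p_j)$ alternate as well. So $\operatorname{Re}r_g$ has at least $N+1$ zeros on $I$ without vanishing identically, which contradicts the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dich}]
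The variety $X$ is irreducible because it is connected and nonsingular. A rationally connected complex surface is rational. Hence, if $Y$ is not geometrically rational, then $\mathcal R(X,Y)$ is nowhere dense by Theorem \ref{thm:rigid}.

Now let $Y$ be geometrically rational. By (F3), there is a regular map $\varphi$ from a Zariski open subset of $\R^2$ to $Y$ that takes some open disc diffeomorphically onto an open set $V\subset Y$. Since $X$ is compact, the smooth maps with image in $V$ form a nonempty open subset of $\Cinf(X,Y)$. Each such map lifts to the disc. Approximating the lift by regular maps to $\R^2$ and composing with $\varphi$ shows that the map lies in the closure of $\mathcal R(X,Y)$. This proves (1).

For (2), let $\mathbf Y$ be a model of $Y$, and let $f:X\to Y$ be a smooth map homotopic to a regular map. By Theorem \ref{thm:main}, it is a limit of regular maps $X\to\mathbf Y(\R)$. Those close enough to $f$ take values in $Y$, because $X$ is compact. Conversely, homotopy classes are open in $\Cinf(X,Y)$, so every limit of regular maps is homotopic to a regular map.
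\end{proof}

\end{document}
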